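\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Periodicity of global minimizers on flat tori]{Periodicity of global minimizers for diblock copolymer melts on arbitrary flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sharp interface Ohta--Kawasaki energy on a flat torus of dimension two or three. We prove that, if the two phases have nearly equal volumes and the non-local coefficient is large enough, then every global minimizer is exactly a periodic lamellar set, and we identify its wave vector. No compatibility between the torus and the intrinsic period is assumed. The lamellae are therefore strained in general, and the main point is to show that they do not buckle. We do this by comparing their bending stiffness with a gap in the spectrum of the torus.
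\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A diblock copolymer is a chain formed by two blocks which repel each other but cannot come apart. A melt of such chains separates into two phases on a mesoscopic scale, and the resulting patterns are remarkably regular. In the strong segregation limit of the theory of Ohta and Kawasaki \cite{OK}, the region $E$ occupied by one phase minimizes
\begin{equation}\label{functional}
J(E)=P(E)+\gamma\int_{\T}|\nabla v_E|^2\,dx,\qquad -\Delta v_E=u_E-m,
\end{equation}
under the constraint $\fint_{\T}u_E\,dx=m$. Here $\T=\R^n/\Lambda$ is a flat torus, $P$ is the perimeter in $\T$, $u_E=\chi_E-\chi_{\T\setminus E}$, $\gamma>0$ and $m\in(-1,1)$.

The central conjecture about \eqref{functional} is that its global minimizers are periodic, with a period of order $\gamma^{-1/3}$ when $\gamma$ is large; see \cite{ACO,ChSt,AFM}. For small $|m|$ they are expected to be \emph{lamellae}, that is, sets of the form
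\[
E_{k,\theta_0}=\Big\{x\in\T:\ \cos(k\cdot x+\theta_0)>-\sin\frac{\pi m}{2}\Big\},\qquad k\in\Lambda^*\setminus\{0\},\quad\theta_0\in\R,
\]
where $\Lambda^*=\{k: k\cdot\lambda\in2\pi\Z\text{ for all }\lambda\in\Lambda\}$. The energy of a lamella per unit volume is
\begin{equation}\label{lamellar}
\frac{|k|}{\pi}+\frac{\gamma\pi^2(1-m^2)^2}{12|k|^2}.
\end{equation}

Periodicity in one dimension goes back to M\"uller \cite{Mu} and to Ren and Wei \cite{RW1}. In higher dimensions Alberti, Choksi and Otto \cite{ACO} proved that the energy of minimizers is uniformly distributed. The second variation of $J$ was computed in \cite{ChSt}. Its positivity implies local minimality, as shown by Acerbi, Fusco and Morini \cite{AFM} on the torus and by Julin and Pisante \cite{JP} under Neumann conditions. Lamellae are known to be global minimizers for small $\gamma$ \cite{ST,AFM} and in thin domains \cite{MS}. For other interaction kernels, stripes have been obtained close to a critical coupling \cite{GS,DR1,DR2}.

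The closest result to ours is the recent theorem of Reggiani \cite{Re}. For $m=0$, on cubic tori of dimension $2\le n\le7$, he proves that the energy per unit volume is at least the minimum of \eqref{lamellar} over all $k\in\R^n\setminus\{0\}$. This bound is attained precisely when $\Lambda^*$ contains a vector of the ideal length, and then all minimizers are lamellae. On a given torus this happens only for a discrete set of values of $\gamma$.

For all other values every lamella is either compressed or stretched, and a new competitor appears. Stretched layers can recover their preferred thickness by undulating. This is the Helfrich--Hurault instability of smectic liquid crystals \cite{dGP}, and for diblock copolymers such wriggled solutions were constructed by Ren and Wei \cite{RW2}. The energy gained in this way can be of the same order as the gaps between the values of \eqref{lamellar} on $\Lambda^*$. It is therefore not clear in advance that minimizers are lamellar. Our main result shows that they are. We write $\sys(\T)$ for the length of a shortest non-zero vector of $\Lambda$.

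\begin{theorem}\label{mainthm}
There exist universal constants $m_0>0$ and $\Gamma_0>0$ with the following property. Let $\T=\R^n/\Lambda$ be any flat torus of dimension $n=2$ or $n=3$, and let
\[
|m|\le m_0,\qquad \gamma\,\sys(\T)^3\ge\Gamma_0 .
\]
Then the global minimizers of \eqref{functional} are exactly the lamellae $E_{k,\theta_0}$ for which $k$ minimizes \eqref{lamellar} in $\Lambda^*\setminus\{0\}$.
\end{theorem}

This proves the periodicity conjecture, in the physical dimensions and for all large $\gamma$, for nearly symmetric melts. It also describes how the minimizers change with $\gamma$, and it has a consequence for the Neumann problem considered in \cite{JP}.

\begin{corollary}\label{cor}
Let $\T$, $m$ and $\gamma$ be as in Theorem \ref{mainthm}.
\begin{enumerate}
\item Let $\rho_1<\rho_2<\cdots$ be the lengths of the non-zero vectors of $\Lambda^*$, and set $\gamma_0=0$ and
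\[
\gamma_j=\frac{12\,\rho_j^2\rho_{j+1}^2}{\pi^3(1-m^2)^2(\rho_j+\rho_{j+1})}.
\]
If $\gamma_{j-1}<\gamma<\gamma_j$, the minimizers are the lamellae with $|k|=\rho_j$. If $\gamma=\gamma_j$, they are those with $|k|\in\{\rho_j,\rho_{j+1}\}$.
\item Let $\Omega=\prod_i(0,a_i)$ and $\Lambda=\prod_i2a_i\Z$. If some optimal $k$ is parallel to a coordinate axis, then every global minimizer of the Neumann problem in $\Omega$ is a lamella parallel to a face. This holds for $\gamma$ in an unbounded union of intervals.
\end{enumerate}
\end{corollary}

On the unit square or cubic torus, for instance, the minimizers run through all the integers $|k|^2/4\pi^2$ which are large sums of two or three squares. In general they are oblique to the axes.

Let us explain informally why buckling does not occur. Choose units in which the ideal period is $4$, and describe slowly modulated layers as the level sets of a phase $\theta$ with $|\nabla\theta|\approx1$. Their energy is approximately
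\[
\int_\T W(|\nabla\theta|)+K(\Delta\theta)^2\,dx ,
\]
where $W$ is the energy density of flat layers and $K$ is a bending stiffness. Let $W_*$ be the energy density of the best lamella on $\T$. By the definition of $W_*$, the Laplacian of $\T$ has no eigenvalue in a certain interval. Testing this gap with a function close to $e^{i\pi\theta/2}$ shows that the integral above is at least $W_*|\T|$ as soon as $K>3/(4\pi^2)$, whatever the lattice. On the other hand, the Euler--Lagrange equation yields $K\ge1/12$. The two estimates fit together because $\pi>3$.

The phase description of stripes is classical in physics \cite{dGP,CN}. Here it has to be made exact, with errors that vanish on flat layers of every thickness, and we must first prove that a minimizer has a phase at all. For the latter we use an identity of Bochner type, similar in spirit to the entropies of Jin and Kohn \cite{JK}. It shows that every defect has a definite cost, whereas for $n\le3$ the \emph{total} energy stored in the strain of the best lamella tends to zero. This is the essential reason for the restriction on the dimension. The constants $m_0$ and $\Gamma_0$ come from compactness and are not explicit. We do not treat $n\ge4$ or intermediate values of $\gamma$.

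The paper is organized as follows. Section 2 contains the normalization and an estimate on the lattice. The energy identity is proved in Section 3. In Section 4 we deduce that the boundary of a minimizer is a stack of almost flat graphs. Section 5 is the core of the paper: there we show that no such critical stack has less energy than the best lamella. Section 6 concludes the proof.

\section{Preliminaries}

Throughout, $n\in\{2,3\}$, $|m|\le1/2$ and $\mu=1-m^2$. The letters $c,C$ denote positive universal constants unless a dependence is indicated, and $a\asymp b$ means $cb\le a\le Cb$. We identify sets and functions on $\T$ with their periodic lifts.

We dilate the torus by the factor $(\frac43\gamma\mu^2)^{1/3}$ and divide the potential by $\mu$. Up to a constant factor the energy becomes
\begin{equation}\label{normalized}
J(E)=P(E)+\frac34\int_\T|b|^2\,dx,\qquad b=-\nabla v,\qquad \diver b=\varrho:=\frac{u-m}{\mu}=\frac1{u+m},
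\end{equation}
where $u=u_E$. We use this normalization from now on. The assumption on $\gamma$ then says that $\sys(\T)$ is large.

Minimizers exist. Their boundary $M=\partial E$ is of class $C^{3,\alpha}$ and satisfies
\begin{equation}\label{EL}
H+\frac3\mu\,v=\text{const}\quad\text{on }M,
\end{equation}
where $\nu$ is the outer normal and $H=\diver_M\nu$; see \cite{ChSt,AFM,JP}. We also recall the following regularity result \cite{Tam,AFM}. Suppose that
\begin{equation}\label{almost}
P(E_i;U)\le P(F;U)+C_0|E_i\triangle F|
\end{equation}
whenever $E_i\triangle F$ is compactly contained in a ball of radius $r_0$ inside the open set $U$. If $E_i\to E_\infty$ in $L^1(U)$ and $\partial E_\infty$ is smooth, then $\partial E_i\to\partial E_\infty$ locally in $C^{1,\alpha}$, and the mean curvatures of $\partial E_i$ are bounded by $C_0$.

In a lamella $|b|$ varies linearly between $0$ and $\pi/(2|k|)$. Hence
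\[
J(E_{k,\theta_0})=W\Big(\frac2\pi|k|\Big)|\T|,\qquad W(\kappa)=\frac\kappa2+\frac1{4\kappa^2}.
\]
The function $W$ is strictly convex and has minimum $W(1)=3/4$. We set
\[
W_*=\min_{k\in\Lambda^*\setminus\{0\}}W\Big(\frac2\pi|k|\Big).
\]

By reduction theory \cite{Ca}, $\Lambda$ has a basis $\lambda_1,\dots,\lambda_n$, with lengths $L_1\ge\dots\ge L_n$, such that $|\sum a_i\lambda_i|\asymp\sum|a_i|L_i$ for all real $a_i$. In particular $\sys(\T)\asymp L_n$, $\operatorname{diam}\T\asymp L_1$ and $|\T|\asymp L_1\cdots L_n$. The next lemma uses the greedy argument of Bambah and Chowla \cite{BC} for sums of squares.

\begin{lemma}\label{lattice}
If $L_n\ge C$, then
\[
\Big(W_*-\frac34\Big)|\T|\le C\,\frac{L_n^{(n-2)/2}}{L_1}\le CL_n^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $k_1,\dots,k_n$ be the dual basis. Gram--Schmidt orthogonalization gives
\[
\Big|\sum_ia_ik_i\Big|^2=\sum_iX_i^2,\qquad X_i=d_i\Big(a_i+\sum_{j>i}c_{ij}a_j\Big),\qquad d_i\asymp L_i^{-1}.
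\]
Put $r_n=\pi^2/4$. Choose the integers $a_n,\dots,a_1$ in turn so that $\sqrt{r_i}-2d_i<X_i\le\sqrt{r_i}-d_i$, and put $r_{i-1}=r_i-X_i^2$. As long as $\sqrt{r_i}\ge2d_i$ we have $r_{i-1}\asymp d_i\sqrt{r_i}$. Since $d_{i-1}\le Cd_i$, we get inductively $\sqrt{r_i}/d_i\ge cL_n^{1/4}$, so the condition holds at each step.

We obtain $k\in\Lambda^*$ with $|k|^2=\pi^2/4-r_0$, where $r_0\asymp L_1^{-1}L_2^{-1/2}$ if $n=2$, and $r_0\asymp L_1^{-1}L_2^{-1/2}L_3^{-1/4}$ if $n=3$. The claim follows from $W_*-3/4\le Cr_0^2$.
\end{proof}

\section{An energy identity}

Let $E$ be an admissible set of finite perimeter, with reduced boundary $M$. The field $b$ belongs to $W^{1,p}(\T)$ for all $p<\infty$, and $\nabla b$ is symmetric with trace $\varrho\ne0$. In particular $b\neq0$ almost everywhere. We write
\[
s=|b|,\qquad e=\frac bs,\qquad S=\nabla b-\varrho\,e\otimes e .
\]
The matrix $S$ vanishes for one-dimensional configurations. We decompose it as
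\[
S=-\beta\,e\otimes e+e\otimes\tau+\tau\otimes e+A,\qquad \tau\cdot e=0,\quad Ae=0 .
\]
Then $|S|^2=\beta^2+2|\tau|^2+|A|^2$, and
\begin{equation}\label{algebra}
\nabla s=(\varrho-\beta)e+\tau,\qquad |\nabla e|\le\frac{|S|}{s},\qquad |\nabla b|^2=\varrho^2-2\varrho\beta+|S|^2 .
\end{equation}

Define three functions of $s$ by
\[
\begin{array}{llll}
g=\frac12(3s-s^3),& f=\frac12s^2,& h=\frac18s^2&\text{for }s\le1,\\[1mm]
g=1,& f=\frac1{2s},& h=\frac1{2s}-\frac3{8s^2}&\text{for }s\ge1 .
\end{array}
\]
They satisfy $2f=g/s-g'$, $2h+sh'=f$ and $0\le h\le f$. The \emph{defect measure} of $E$ is the non-negative measure
\[
\D=\big(1-g(s)\,e\cdot\nu\big)\Ha^{n-1}\llcorner M+\Big[\frac34(s^2-1)_++\mu\big((f-h)\beta^2+f|\tau|^2+h|A|^2\big)\Big]dx .
\]
Its surface density is at least $c\big((1-s)_+^2+|e-\nu|^2\big)$. Its volume density is at least $c\min(s^2,s^{-2})|S|^2$.

\begin{proposition}\label{identity}
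For every admissible set $E$,
\[
J(E)-\frac34|\T|=\D(\T)+2m\int_\T f(s)\beta\,dx .
\]
\end{proposition}

\begin{proof}
As $b$ is a gradient, $\diver(\varrho b-\nabla b\,b)=\varrho^2-|\nabla b|^2$ in distributions. This is clear for smooth gradients and follows by approximation in general. By \eqref{algebra}, for every $C^1$ function $\tilde h$,
\begin{equation}\label{null}
\diver\big(\tilde h(s)(\varrho b-\nabla b\,b)\big)=(2\tilde h+s\tilde h')(\varrho\beta-\beta^2-|\tau|^2)+\tilde h\,(\beta^2-|A|^2).
\end{equation}
Taking $\tilde h=h$ and integrating, we find
\begin{equation}\label{bochner}
\int_\T f\varrho\beta\,dx=\int_\T(f-h)\beta^2+f|\tau|^2+h|A|^2\,dx .
\end{equation}
The field $X=g(s)e$ is continuous, belongs to $W^{1,p}$, and $\diver X=g'\varrho+2f\beta$. Since $(u+m)\varrho=1$ and $u+m=\mu\varrho+2m$,
\[
\int_MX\cdot\nu\,d\Ha^{n-1}=\frac12\int_\T(u+m)\diver X\,dx=\int_\T\frac12g'+\mu f\varrho\beta+2mf\beta\,dx .
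\]
It remains to use \eqref{bochner} and the equality $\frac12g'+\frac34s^2=\frac34+\frac34(s^2-1)_+$.
\end{proof}

\section{Absence of defects}

In this section $E$ is a global minimizer and $D=\D(\T)$. By an \emph{ideal lamella} we mean a lamella in $\R^n$ with $m=0$ and $|k|=\pi/2$. Its field $b_0$ is a triangle wave of period $4$, and its interfaces are the planes on which $|b_0|=1$.

\begin{lemma}\label{compact}
For every $\eps\in(0,1)$ there is $\delta>0$ with the following property. Assume $|m|\le\delta$, $\sys(\T)\ge4/\delta$ and $\D(B_{1/\delta}(x))\le\delta$. Then there is an ideal lamella such that, in $B_{10}(x)$, we have $|b-b_0|\le\eps$ and $E$ is obtained from this lamella by replacing each interface by a graph of $C^3$ norm at most $\eps$. Moreover $|\nabla b|\le C$ in $B_9(x)$.
\end{lemma}

\begin{proof}
Consider minimizers $E_i$ satisfying the assumptions with $x=0$ and $\delta_i\to0$. It suffices to prove convergence to an ideal lamella along a subsequence.

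\textbf{Step 1:} The term $(s^2-1)_+$ in $\D$ bounds $b_i$ in $L^2_{loc}$. Since $|\varrho_i|\le2$, the fields $b_i$ are bounded in $W^{1,p}_{loc}$, and a subsequence converges locally uniformly to some $b$ with $|b|\le1$. For any cut-off function $\chi$,
\[
\int_{M_i}\chi\,d\Ha^{n-1}\le\int\chi\,d\D_i+\int_{E_i}\diver\big(\chi g(s_i)e_i\big)\,dx .
\]
So the perimeters are locally bounded and we may assume that $E_i\to E_\infty$ in $L^1_{loc}$. In the limit, with $u=u_{E_\infty}$, we have $\diver b=u$ and $s^2\nabla b=u\,b\otimes b$. By lower semicontinuity, $g(s)e\cdot\nu=1$, and so $s=1$, almost everywhere on the reduced boundary of $E_\infty$.

Let $U$ be a component of $\{s<1\}$. Then $u$ is constant in $U$ and $b$ is analytic there. Where $s>0$ we have $\nabla e=0$ and $\nabla b=u\,e\otimes e$. By analyticity $b=u\,(x\cdot e_U-c_U)e_U$ in $U$, for a constant unit vector $e_U$ and a constant $c_U$. As $s=1$ on $\partial U$, the set $U$ is the whole slab $|x\cdot e_U-c_U|<1$. The set $\{s=1\}$ is negligible, because $|\nabla s|=1$ almost everywhere. Thus the slabs tile $\R^n$, and the continuity of $b$ forces the sign of $u$ to alternate. Hence $E_\infty$ is an ideal lamella.

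\textbf{Step 2:} Fix $R>0$ and a smooth field $Y$, compactly supported in $B_{R+10}\setminus\overline{B}_R$, with $\int_{E_\infty}\diver Y\ne0$. Let $F$ be a perturbation of $E_i$ in a small ball contained in $B_R$. For large $i$ we can restore the volume by following the flow of $Y$ for a time $O(|E_i\triangle F|)$. This changes the perimeter and the symmetric difference by $O(|E_i\triangle F|)$, uniformly in $i$.

The resulting change $\sigma$ of $\varrho_i$ is bounded, has zero mean and is supported in $B_{R+10}$. So $\int|b_i|^2$ changes by
\[
2\int(v_i-v_i(0))\sigma\,dx+\|\sigma\|_{H^{-1}}^2\le C(R)\|\sigma\|_{L^1}.
\]
Hence \eqref{almost} holds in $B_R$, and $M_i$ converges locally in $C^{1,\alpha}$ with bounded mean curvature. By \eqref{EL} the mean curvature is bounded in $C^{1,\alpha}$. Schauder estimates then give convergence in $C^3$.

Finally,
\begin{equation}\label{single}
\Delta b=\nabla\varrho=-\frac2\mu\,\nu\,\Ha^{n-1}\llcorner M .
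\end{equation}
A single layer potential with H\"older density on a $C^2$ surface has a gradient which is bounded in terms of the H\"older norm of the density, and continuous up to each side of the surface \cite{Mi}. This gives the bound on $\nabla b$.
\end{proof}

Let $\delta_0$ correspond to $\eps=1/100$, and assume $|m|\le\delta_0$ and $\sys(\T)\ge4/\delta_0$. Let $\chi$ be the convolution of the characteristic function of $\{x:\D(B_{1/\delta_0}(x))\le\delta_0\}$ with a fixed mollifier supported in $B_{1/2}$. By Fubini's theorem,
\begin{equation}\label{bad}
|\{\chi<1\}|\le CD,\qquad |\nabla\chi|+|\nabla^2\chi|\le C.
\end{equation}
The description in Lemma \ref{compact} is valid within distance $8$ of $\supp\chi$. In particular, on $\supp\chi$ the region $\{s\le3/4\}$ is at a definite distance from $M$, and there $b$ is harmonic with bounded derivatives.

\begin{lemma}\label{linear}
Let $S^\pm$ be the traces of $S$ on the two sides of $M$. Then
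\[
\int_{\{s\le3/4\}}\chi|\nabla^2b|^2\,dx+\int_M\chi\big((1-s)^2+|S^+|^2+|S^-|^2\big)\,d\Ha^{n-1}\le CD .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1:} Let $x\in\supp\chi$ with $1/4\le s(x)\le3/4$. In $B=B_{1/10}(x)$ the field $b$ is harmonic and $s\ge1/8$. By \eqref{algebra} and the Poincar\'e inequality, $\nabla b=\varrho\,e\otimes e+S$ is within $C\D(B)^{1/2}$ of a constant matrix in $L^2(B)$. Hence $|\nabla^2b(x)|^2\le C\D(B)$, and
\[
\int_{\supp\chi\cap\{1/4\le s\le3/4\}}|\nabla^2b|^2\,dx\le CD.
\]
Now take a smooth $\phi\ge0$ with $\phi(s)=1-s^2$ for $s\le1/4$ and $\phi(s)=0$ for $s\ge3/4$. Where $s<1/4$ we have $\Delta\phi(s)=-2|\nabla b|^2\le-c$. Since $|\nabla^2b|^2$ is subharmonic away from $M$, the previous estimate and \eqref{bad} give
\[
0\le\int_\T|\nabla^2b|^2\Delta(\chi\phi(s))\,dx\le-c\int_{\{s<1/4\}}\chi|\nabla^2b|^2\,dx+CD .
\]

\textbf{Step 2:} The integral of $(1-s)_+^2$ over $M$ is controlled by $D$ by definition. If $x\in M\cap\supp\chi$ and $s(x)>1$, then $s-1\ge(s(x)-1)/2$ on a normal segment of length $c(s(x)-1)$, because $s$ is Lipschitz. Thus $\int_M\chi(s-1)_+^2\le C\int_\T(s^2-1)_+\le CD$.

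\textbf{Step 3:} Let $x\in M\cap\supp\chi$. All balls in this step are centred at $x$, and $\Theta=\D(B_{1/2})^{1/2}$. In $B_{1/2}$ we have $s\ge1/3$, so there is a unit vector $e_0$ with $\|e-e_0\|_{H^1(B_{1/2})}\le C\Theta$. The trace inequality and the surface part of $\D$ give $\|\nu-e_0\|_{L^2(M\cap B_{1/3})}\le C\Theta$.

Fix a unit vector $T\perp e_0$, and let $B_M$ be the second fundamental form of $M$. We have
\[
\Delta_M(\nu\cdot T)+|B_M|^2\,\nu\cdot T=\nabla_MH\cdot T,
\]
and $|\nabla_MH|\le C|e-\nu|$ by \eqref{EL}. Therefore $\nu\cdot T$ is bounded by $C\Theta$ in $H^2(M\cap B_{1/4})$, and hence in $C^{0,1/2}$. Since $\|b\cdot T\|_{L^2(B_{1/2})}\le C\Theta$, equation \eqref{single} yields
\[
|b\cdot T|+|\nabla b\,T|\le C\Theta\quad\text{in }B_{1/8}\setminus M.
\]
This holds for all such $T$, and $\nabla b$ is symmetric with trace $\varrho$. It follows that $|S^\pm(x)|\le C\Theta$. We conclude by squaring and integrating over $x\in M\cap\supp\chi$.
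\end{proof}

The last term in Proposition \ref{identity} is linear in $S$. We now show that it is nevertheless controlled by $D$.

\begin{proposition}\label{coercive}
There is a universal $\delta_1>0$ such that, if $|m|\le\delta_1$ and $\sys(\T)\ge1/\delta_1$, then
\[
D\le2\Big(J(E)-\frac34|\T|\Big).
\]
\end{proposition}

\begin{proof}
It is enough to prove that $|\int_\T f\beta\,dx|\le CD$. Since $|f\beta|\le(f-h)\beta^2+1$, by \eqref{bad} we only need to estimate $\int\chi f\beta$.

Take a smooth $\phi$ with $\phi=1/8$ on $[0,1/4]$ and $\phi=0$ on $[3/4,\infty)$. Away from $M$, the function $Q=|\nabla b|^2-\varrho^2=-2\varrho\beta+|S|^2$ satisfies $\Delta Q=2|\nabla^2b|^2$. By Lemma \ref{linear},
\[
\int_\T\varrho^{-3}Q\,\Delta(\chi\phi(s))\,dx=2\int_\T\varrho^{-3}\chi\phi(s)|\nabla^2b|^2\,dx=O(D).
\]
Away from $M$ we also have $s\Delta s=|\tau|^2+|A|^2$. So on $\supp\chi$ the function $\Delta\phi(s)$ equals $\varrho^2\phi''(s)+O(|S|)$, and it vanishes unless $1/4\le s\le3/4$. Using \eqref{bad} for the derivatives of $\chi$, we get
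\begin{equation}\label{first}
\int_\T\chi\,\phi''(s)\beta\,dx=O(D).
\end{equation}

Next define $\tilde h$ by $s^2\tilde h(s)=\int_0^st\,(f(t)-\phi''(t))\,dt$. Then $2\tilde h+s\tilde h'=f-\phi''$, and $\tilde h=s^2/8$ near $0$. Moreover $\tilde h(1)=0$, because $\int_0^1tf\,dt=1/8=\int_0^1t\phi''\,dt$. Multiply \eqref{null} by $\chi/\varrho$ and integrate over $E$ and over its complement separately. The quadratic terms are bounded by $Cs^2|S|^2$. Since $\varrho b-\nabla b\,b=-Sb$, the boundary terms are bounded by
\[
C\int_M\chi\,|1-s|\,(|S^+|+|S^-|)\,d\Ha^{n-1}\le CD .
\]
Hence $\int\chi(f-\phi'')\beta=O(D)$. Adding \eqref{first} completes the proof.
\end{proof}

\begin{definition}\label{flat}
An admissible set is \emph{$\eps$-flat} if $|m|\le\eps$ and, in suitable orthonormal coordinates $(y,z)\in\R^{n-1}\times\R$, its lift is the union over even $j\in\Z$ of the layers
\[
\Omega_j=\{\zeta_j(y)<z<\zeta_{j+1}(y)\},
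\]
where $\zeta_j\in C^3(\R^{n-1})$, $|\nabla\zeta_j|\le\eps$ and $|\zeta_{j+1}-\zeta_j-2|\le\eps$ for all $j\in\Z$.
\end{definition}

\begin{proposition}\label{graphs}
For every $\eps>0$ there is $\delta>0$ such that, if $|m|\le\delta$ and $\sys(\T)\ge1/\delta$, then every global minimizer is $\eps$-flat.
\end{proposition}

\begin{proof}
Since $J(E)\le W_*|\T|$, Proposition \ref{coercive} and Lemma \ref{lattice} give
\begin{equation}\label{small}
D\le CL_n^{(n-2)/2}L_1^{-1}\le CL_n^{-1/2}.
\end{equation}
So for small $\delta$ Lemma \ref{compact} applies at every point, with an accuracy as good as we wish, and $\chi\equiv1$. It remains to show that the direction of the layers is almost the same everywhere.

Let $\phi$ be smooth, with $\phi=0$ on $[0,1/4]$ and $\phi=1$ on $[3/4,\infty)$, and set
\[
N=\phi(s)\,e\otimes e+(1-\phi(s))\,\varrho^{-1}\nabla b .
\]
This matrix field is Lipschitz on $\T$, with
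\[
|\nabla N|\le C|S|\,\chi_{\{s\ge1/4\}}+C|\nabla^2b|\,\chi_{\{s\le3/4\}}.
\]
By Lemma \ref{linear}, $\|\nabla N\|_{L^\infty}\le C$ and $\|\nabla N\|^2_{L^2(\T)}\le CD$.

A ball of radius $\rho\le CL_1$ covers each point of $\T$ at most $C(1+\rho/L_n)^{n-1}$ times. By the Poincar\'e inequality, the averages of $N$ over a ball of radius $\rho$ and over any ball of radius $\rho/2$ inside it differ by at most
\[
C\rho^{1-n/2}(1+\rho/L_n)^{(n-1)/2}D^{1/2}.
\]
We sum over dyadic radii, from $r\in(0,1)$ up to a multiple of the diameter of $\T$, and obtain
\[
\operatorname{osc}_\T N\le Cr+C(r^{-1/2}+\log L_n)D^{1/2}+C\big(DL_1L_n^{1-n}\big)^{1/2}.
\]
By \eqref{small}, the right-hand side is arbitrarily small if first $r$ and then $\delta$ are small.

On $M$ we have $N=e\otimes e$, and $e$ is close to $\nu$. Thus $\nu$ is uniformly close to $\pm e_*$ for one fixed unit vector $e_*$. Each component of the lift of $M$ is complete, so its projection onto $e_*^\perp$ is a covering map. It is therefore an entire graph of small slope. These graphs are disjoint, hence ordered, and Lemma \ref{compact} shows that consecutive ones are at vertical distance close to $2$.
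\end{proof}

\section{Minimality among graphs}

The aim of this section is the following result, whose proof works in any dimension.

\begin{proposition}\label{core}
There is $\eps_0>0$ such that every $\eps_0$-flat set $E$ satisfying \eqref{EL} has $J(E)\ge W_*|\T|$. If equality holds, then $E$ is a lamella.
\end{proposition}

Let $E$ be $\eps$-flat with $\eps$ small. We first introduce a coordinate $t$ that labels the layers. Put $\omega_j=1+(-1)^jm$, so that $\varrho=(-1)^j/\omega_j$ in $\Omega_j$. Let $t_0=0$ and $t_{j+1}=t_j+2\omega_j$. For $t_j<t<t_{j+1}$ define
\[
\omega=\omega_j,\quad r=\frac{t-t_j}{\omega_j}-1,\quad \varphi=\frac{\zeta_j+\zeta_{j+1}}2,\quad \ell=\frac{\zeta_{j+1}-\zeta_j}{2\omega_j},\quad \zeta(y,t)=\varphi+\omega r\ell .
\]
Thus $\varphi$ is the height of the middle surface of a layer, and $\ell=\partial_t\zeta=1+O(\eps)$ measures its thickness. The function $\zeta$ is the piecewise linear interpolation of the $\zeta_j$.

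A vector $\lambda=(\lambda',\lambda_n)\in\Lambda$ shifts the index $j$ by an even integer $2j(\lambda)$, which is additive in $\lambda$. Hence
\begin{equation}\label{equiv}
\zeta(y+\lambda',t+4j(\lambda))=\zeta(y,t)+\lambda_n .
\end{equation}
The vectors $(\lambda',4j(\lambda))$ form a lattice $\Lambda'$, and $(y,t)\mapsto(y,\zeta(y,t))$ induces a bi-Lipschitz map from $\T'=\R^n/\Lambda'$ onto $\T$. The functions $\ell$ and $\nabla_y\varphi$ are defined on $\T'$, and the slices $\{t=\text{const}\}$ of $\T'$ are tori.

We write $\|\cdot\|$ for the norm of $L^2(\T')$, and we normalize Fourier coefficients on $\T'$ so that $\|\ell\|^2=\sum_\xi|\hat\ell(\xi)|^2$. For $\xi=(\xi',\xi_n)$ we put $q=|\xi'|$. Multipliers depending only on $q$ act slice by slice. Integration by parts gives $\|\nabla_y^2\varphi\|=\|\Delta_y\varphi\|$, and likewise for $\ell$.

Let $R\ge2$ be a constant to be chosen, and let $\eta$ be the Gaussian kernel with Fourier multiplier $\hat\eta=e^{-R^2|\xi|^2}$. The distance of $E$ from the family of all lamellae will be measured by
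\[
\Rr=\|\Delta_y\varphi\|^2+\Rr_1,\qquad \Rr_1=\sum_\xi\big(1-\hat\eta^2+q^2+q^4\big)|\hat\ell|^2 .
\]
The constants $c,C$ below do not depend on $R$. Finally, let $\langle p\rangle=\sqrt{1+|p|^2}$ and
\[
F(\ell,p)=\ell\,W\Big(\frac{\langle p\rangle}\ell\Big)=\frac{\langle p\rangle}2+\frac{\ell^3}{4\langle p\rangle^2}.
\]

\begin{lemma}\label{layers}
We have
\[
J(E)\ge\int_{\T'}F(\ell,\nabla_y\varphi)+\frac1{12}\|\Delta_y\varphi\|^2+\sum_\xi\Big(\frac{q^6}{4(3+q^2)}-\frac{q^2}2\Big)|\hat\ell|^2-C\eps\Rr .
\]
\end{lemma}

\begin{proof}
Write $p=\nabla_y\varphi$. Since $\omega_{j-1}+\omega_j=2$, we may assign to $\Omega_j$ the fraction $\omega_j/2$ of each of its two interfaces. This gives
\begin{equation}\label{per}
P(E)=\int_{\T'}\frac{\langle p+\omega\nabla_y\ell\rangle+\langle p-\omega\nabla_y\ell\rangle}4\ge\int_{\T'}\frac{\langle p\rangle}2+\frac14\|\nabla_y\ell\|^2-C\eps\Rr .
\end{equation}

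For every $\psi\in H^1(\T)$,
\begin{equation}\label{split}
\int_\T|b|^2=\int_\T\big(2\varrho\psi-|\nabla\psi|^2\big)+\int_\T|\nabla(v-\psi)|^2 .
\end{equation}
We use a parabolic profile, as in P\'olya's bound for the torsional rigidity \cite{Po}. In $\Omega_j$ we take
\[
\psi=\frac{\varrho a}2\big(d^2-(z-\varphi)^2\big),\qquad d=\omega_j\ell,\quad a=\langle p\rangle^{-2},
\]
so that $\psi=0$ on $M$. The integral of $2\varrho\psi-|\nabla\psi|^2$ across $\Omega_j$ in the variable $z$ is
\[
\varrho^2\Big(\frac23ad^3-2a^2d^3|\nabla_yd|^2-\frac43ad^4\,\nabla_yd\cdot\nabla_ya-\frac4{15}d^5|\nabla_ya|^2\Big).
\]
Here $\varrho^2d^3=\omega_j\ell^3$ and $|\nabla_ya|\le C\eps|\nabla_y^2\varphi|$. The layer has length $2\omega_j$ in $t$, so
\begin{equation}\label{torsion}
\int_\T\big(2\varrho\psi-|\nabla\psi|^2\big)\ge\int_{\T'}\frac{\ell^3}{3\langle p\rangle^2}-\|\nabla_y\ell\|^2-C\eps\Rr .
\end{equation}

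For the last term in \eqref{split}, we pull $v-\psi$ back from $\Omega_j$ to a function $w$ on the slab $|r|<1$ by the map $(y,r)\mapsto(y,\varphi+dr)$. This changes the Dirichlet integral by a factor $1+O(\eps)$. Let $w_e$ and $w_o$ be the half-sum and the half-difference of the traces of $w$ on $r=1$ and $r=-1$. Minimizing for each Fourier mode in $y$, we find
\[
\frac12\iint|\nabla w|^2\,dr\,dy\ge\sum q\coth q\,|\hat w_o|^2+q\tanh q\,|\hat w_e|^2\ge\sum|\hat w_o|^2+\frac{3q^2}{3+q^2}|\hat w_e|^2 ,
\]
since $1\le q\coth q\le1+q^2/3$.

The traces of $w$ are those of $v$, and they are given by \eqref{EL}. On the graph of $\zeta_j$ we have $H=(-1)^j\Delta\zeta_j+O(\eps|\nabla^2\zeta_j|)$. Therefore, up to errors bounded by $C\eps(|\nabla_y^2\varphi|+|\nabla_y^2\ell|)$,
\[
w_o=\frac{(-1)^j}3\Delta_y\varphi,\qquad w_e=\text{const}+\frac{(-1)^j}3\Delta_y\ell .
\]
The multiplier $3q^2/(3+q^2)$ is bounded and annihilates constants. Summing over the layers, we obtain
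\begin{equation}\label{bending}
\int_\T|\nabla(v-\psi)|^2\ge\frac19\|\Delta_y\varphi\|^2+\sum_\xi\frac{q^6}{3(3+q^2)}|\hat\ell|^2-C\eps\Rr .
\end{equation}
The lemma follows by adding to \eqref{per} three quarters of \eqref{torsion} and \eqref{bending}.
\end{proof}

We now define the phase. Let $Z=\eta*\zeta$, and set
\[
V=(\partial_t\zeta,\nabla_y\zeta),\qquad \bar V=\eta*V=(\partial_tZ,\nabla_yZ),\qquad\bar\ell=\eta*\ell=\partial_tZ.
\]
Since $|V-(1,0)|\le C\eps$, we have
\begin{equation}\label{sup}
|\bar V-(1,0)|+|\nabla\bar V|+|\nabla^2\bar V|\le C\eps .
\end{equation}
The function $Z$ also satisfies \eqref{equiv}, so $(y,t)\mapsto(y,Z(y,t))$ induces a diffeomorphism from $\T'$ onto $\T$. Define $\theta$ by $\theta(y,Z(y,t))=t$. Then $e^{i\pi\theta/2}$ is a smooth function on $\T$, and
\begin{equation}\label{phase}
\nabla\theta=\frac{(-\nabla_yZ,1)}{\partial_tZ},\qquad\kappa:=|\nabla\theta|=\frac{\langle\nabla_yZ\rangle}{\partial_tZ},\qquad\int_{\T'}F(\bar V)=\int_\T W(\kappa).
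\end{equation}
We shall use that $\partial_t\nabla_y\zeta=\nabla_y\ell$ and $\nabla_y^2\zeta=\nabla_y^2\varphi+\omega r\nabla_y^2\ell$, whence
\begin{equation}\label{H1}
\|\nabla\nabla_y\zeta\|^2\le C\Rr .
\end{equation}

\begin{lemma}\label{smoothing}
We have
\[
J(E)\ge\int_\T W(\kappa)+\frac1{12}\|\Delta_y\varphi\|^2+c\,\Rr_1-CR^2\eps\Rr .
\]
\end{lemma}

\begin{proof}
At $(1,0)$ we have $F_{\ell\ell}=3/2$, and all the other second derivatives of $F$ vanish. Since $V=(\ell,\nabla_y\varphi+\omega r\nabla_y\ell)$ and $r$ has zero mean in each layer,
\[
\int_{\T'}F(\ell,\nabla_y\varphi)\ge\int_{\T'}F(V)-C\eps\|\nabla_y\ell\|^2 .
\]
For any two points $x,x'$, Taylor's formula gives
\begin{multline*}
F(V(x'))\ge F(\bar V(x))+\nabla F(\bar V(x))\cdot(V(x')-\bar V(x))\\
+\frac34\big(\ell(x')-\bar\ell(x)\big)^2-C\eps|V(x')-\bar V(x)|^2 .
\end{multline*}
We integrate against $\eta(x-x')$ over $x'\in\R^n$ and $x\in\T'$. The linear term disappears, and
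\[
\int_{\T'}F(V)\ge\int_{\T'}F(\bar V)+\frac34\sum_\xi(1-\hat\eta^2)|\hat\ell|^2-C\eps\sum_\xi(1-\hat\eta^2)|\hat V|^2 .
\]
The last sum is at most $CR^2\Rr$, by \eqref{H1} and the inequality $1-\hat\eta^2\le2R^2|\xi|^2$.

In view of Lemma \ref{layers} and \eqref{phase}, it remains to check that, with $X=q^2$,
\begin{equation}\label{symbol}
\frac32(1-\hat\eta^2)-X+\frac{X^3}{2(3+X)}\ge c\,(1-\hat\eta^2+X+X^2).
\end{equation}
If $X\le1$, then $1-\hat\eta^2\ge1-e^{-8X}\ge(1-e^{-8})X$, and \eqref{symbol} is clear. If $X\ge1$, then $\hat\eta^2\le e^{-8}$, and
\[
\frac32-X+\frac{X^3}{2(3+X)}=\frac{(X-2)^2(X+2)+X+1}{2(X+3)} .
\]
This is at least $1/4$ and grows quadratically, so \eqref{symbol} holds again.
\end{proof}

Lemma \ref{smoothing} does not see the arithmetic of $\Lambda$, and by itself it would allow $\kappa$ to take the ideal value $1$. The lattice enters through the next lemma.

\begin{lemma}\label{spectral}
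We have
\[
\int_\T W(\kappa)\ge W_*|\T|-\frac3{4\pi^2}\|\Delta_y\varphi\|^2-C(R^{-1}+\eps)\Rr .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1:} We estimate the derivatives of the phase. For $X\ge0$ we have $(X+X^2)e^{-X}\le C(1-e^{-X})$. With $X=2R^2|\xi|^2$ this gives
\[
\|\nabla\bar\ell\|+\|\nabla^2\bar\ell\|\le CR^{-1}\Rr^{1/2}.
\]
Together with \eqref{H1}, it follows that $\|\nabla\bar V\|+\|\nabla^2\bar V\|\le C\Rr^{1/2}$. Moreover
\[
\Delta_yZ=\eta*\Delta_y\varphi+\diver_y\big(\eta*(\omega r\nabla_y\ell)\big),
\]
and $q\hat\eta\le C/R$. Hence $\|\Delta_yZ\|\le\|\Delta_y\varphi\|+CR^{-1}\Rr^{1/2}$.

By \eqref{sup}, \eqref{phase} and the chain rule, at corresponding points of $\T$ and $\T'$,
\begin{gather*}
|\Delta\theta+\Delta_yZ+\partial_t\bar\ell|\le C\eps|\nabla\bar V|,\\
|\nabla\kappa|+|\nabla^2\kappa|\le C\big(|\nabla\bar\ell|+|\nabla^2\bar\ell|\big)+C\eps\big(|\nabla\bar V|+|\nabla^2\bar V|\big).
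\end{gather*}
The Jacobian of the change of variables is $1+O(\eps)$. Therefore
\begin{equation}\label{derivs}
\begin{split}
\|\Delta\theta\|_{L^2(\T)}&\le\|\Delta_y\varphi\|+C(R^{-1}+\eps)\Rr^{1/2},\\
\|\nabla\kappa\|_{L^2(\T)}+\|\nabla^2\kappa\|_{L^2(\T)}&\le C(R^{-1}+\eps)\Rr^{1/2}.
\end{split}
\end{equation}

\textbf{Step 2:} Let $\kappa_-\le1\le\kappa_+$ be the positive solutions of $W=W_*$. The vector $\frac\pi2\fint_\T\nabla\theta$ belongs to $\Lambda^*$ and has length $\frac\pi2+O(\eps)$. Hence $\kappa_\pm=1+O(\eps)$. By the definition of $W_*$, no $k\in\Lambda^*$ satisfies $\kappa_-<\frac2\pi|k|<\kappa_+$. Setting $\sigma_\pm=(\kappa_+^2\pm\kappa_-^2)/2$, Parseval's identity gives
\begin{equation}\label{gap}
\int_\T\Big|\frac4{\pi^2}\Delta\Psi+\sigma_+\Psi\Big|^2\ge\sigma_-^2\int_\T|\Psi|^2\qquad\text{for all }\Psi\in H^2(\T;\mathbb{C}).
\end{equation}
The third root of the cubic $4\kappa^2(W(\kappa)-W_*)$ is $-\kappa_0$, where $\kappa_0=1/(2\kappa_-\kappa_+)$. Thus
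\[
W(\kappa)-W_*=a^2\big((\sigma_+-\kappa^2)^2-\sigma_-^2\big),\qquad a=a(\kappa)=\Big(\frac{\kappa+\kappa_0}{2\kappa^2(\kappa+\kappa_-)(\kappa+\kappa_+)}\Big)^{1/2}.
\]
Near $\kappa=1$ the function $a$ has bounded derivatives, and $a^2=\frac3{16}+O(\eps)$ on the range of $\kappa$.

We apply \eqref{gap} to $\Psi=a(\kappa)e^{i\pi\theta/2}$, for which
\[
e^{-i\pi\theta/2}\Big(\frac4{\pi^2}\Delta\Psi+\sigma_+\Psi\Big)=(\sigma_+-\kappa^2)a+\frac4{\pi^2}\Delta a+\frac{2i}\pi\big(a\Delta\theta+2\nabla a\cdot\nabla\theta\big).
\]
An integration by parts shows that $|\int_\T(\sigma_+-\kappa^2)a\,\Delta a|\le C\int_\T|\nabla\kappa|^2$. Since $\frac4{\pi^2}\cdot\frac3{16}=\frac3{4\pi^2}$, we arrive at
\[
0\le\int_\T W(\kappa)-W_*+\Big(\frac3{4\pi^2}+C\eps\Big)(\Delta\theta)^2+C\big(|\Delta\theta||\nabla\kappa|+|\nabla\kappa|^2+|\nabla^2\kappa|^2\big)\,dx .
\]
The lemma now follows from \eqref{derivs}.
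\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Lemmas \ref{smoothing} and \ref{spectral} give
\[
J(E)-W_*|\T|\ge\Big(\frac1{12}-\frac3{4\pi^2}\Big)\|\Delta_y\varphi\|^2+c\,\Rr_1-C(R^{-1}+R^2\eps)\Rr .
\]
The first coefficient is positive because $\pi^2>9$. Choosing first $R$ large and then $\eps_0$ small, we conclude that
\[
J(E)\ge W_*|\T|+c\,\Rr .
\]
If $J(E)=W_*|\T|$, then $\Rr=0$. So $\ell$ is constant, and $\nabla_y\varphi$, being harmonic and periodic, is constant on each slice. The graphs are then parallel hyperplanes, and the layers have vertical widths $2(1\pm m)\ell$ alternately. Thus $E$ is a lamella.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $\eps_0$ be given by Proposition \ref{core}, and let $\delta\le1/2$ be given by Proposition \ref{graphs} for $\eps=\eps_0$. We take $m_0=\delta$ and $\Gamma_0=2\delta^{-3}$. After the dilation of Section 2 the cube of the systole is at least $\frac43\mu^2\Gamma_0\ge\delta^{-3}$.

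Let $E$ be a global minimizer. It satisfies \eqref{EL}, and it is $\eps_0$-flat by Proposition \ref{graphs}. Proposition \ref{core} then gives $J(E)\ge W_*|\T|$. The opposite inequality holds by comparison with an optimal lamella. Hence equality holds, $E$ is a lamella, and its wave vector minimizes \eqref{lamellar}. Conversely, every optimal lamella has energy $W_*|\T|$ and is therefore a global minimizer.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The expression \eqref{lamellar} is strictly convex in $|k|$. Its value at $\rho_{j+1}$ is smaller than its value at $\rho_j$ exactly when $\gamma>\gamma_j$, and the sequence $\gamma_j$ is increasing. This proves (1).

For (2), even reflection across the faces of $\Omega$ turns an admissible set in $\Omega$ into an admissible set in $\T$, and multiplies the energy by $2^n$. By assumption, some global minimizer on $\T$ arises in this way. So the reflection of any Neumann minimizer is a global minimizer on $\T$, and hence a lamella. A lamella invariant under all the reflections is parallel to a face. Finally, all the numbers $\pi i/a_1$ with $i\ge1$ occur among the $\rho_j$, and (1) provides the intervals.
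\end{proof}

\end{document}
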